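\documentclass[a4paper,11pt,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,total={6.6in,9.7in}]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\Id}{Id}

\title{Determinants, Zeta Functions, and Free Energy of Riemannian Two-Spheres}
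\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 58J52; Secondary 58J50, 35P15, 81T55}

\begin{document}
\begin{abstract}
We prove that, among all Riemannian metrics of a given area on the two-sphere, the round metric uniquely maximizes the free energy of a free scalar field. This holds at every temperature, and for every mass and curvature coupling for which the field is stable. It establishes the scalar case of a conjecture of Fischetti, Wallis, and Wiseman. We also show that the round metric maximizes $\det(-\Delta+m^2)$ for every $m$, extending Onofri's theorem, and that it extremizes the spectral zeta function on the whole interval $(-1,1)$. These results follow from a lower bound for the regularized trace of the resolvent of a Schr\"odinger operator, which is valid in every genus and sharp on the sphere.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

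Metrics of constant curvature are singled out by several extremal properties of their spectra. Among all metrics of a fixed area on the two-sphere, the round one has the largest first eigenvalue and the largest determinant of the Laplacian. The determinant describes a massless field, and its extremal property is proved by means of conformal invariance. One would like to know whether this property survives when the field is given a mass or a temperature, so that conformal invariance is lost. In this paper, we prove that it does: the round metric is the unique maximizer of the determinant for every mass, and of the free energy for every mass and every temperature.

Let $(\Sigma,g)$ be a closed connected oriented Riemannian surface of genus $\gamma$. We denote its area by $A$, its area measure by $dA$, and its Gauss curvature by $K$, and we write $\Delta=\operatorname{div}\nabla$. For $q\in C^\infty(\Sigma,\R)$, set
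\[
 H:=-\Delta+q,\qquad \bar q:=\frac1A\int_\Sigma q\,dA,
\]
and let $\lambda_0\le\lambda_1\le\cdots$ be the eigenvalues of $H$. We call $H$ \emph{positive} if $\lambda_0>0$. Testing with constants shows that $\bar q>0$ in this case. The \emph{heat trace} and the \emph{zeta function} of a positive operator are
\[
 Z_H(t):=\sum_j e^{-t\lambda_j},\qquad \zeta_H(p):=\sum_j\lambda_j^{-p}.
\]
The second series converges for $\operatorname{Re}p>1$ and extends meromorphically to $\C$, with a single pole at $p=1$. The \emph{determinant} is $\det H:=\exp(-\zeta_H'(0))$, and the \emph{free energy} at temperature $T\ge0$ is
\begin{equation}\label{eq:free}
 \cF_T(H):=\frac12\,\zeta_H\Bigl(-\frac12\Bigr)+T\sum_j\log\bigl(1-e^{-\sqrt{\lambda_j}/T}\bigr).
\end{equation}
At $T=0$ the sum is omitted, and $\cF_0(H)$ is the \emph{Casimir energy}. We also allow $q=0$, in which case the eigenvalue $\lambda_0=0$ is left out of $\zeta_H$ and of \eqref{eq:free}.

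The first extremal result is due to Hersch \cite{Her70}, who showed that the round metric maximizes $\lambda_1(-\Delta)$ and minimizes the sum of the first three reciprocal eigenvalues. For recent quantitative versions, see \cite{Liu26}. Polyakov's formula \cite{Pol81} expresses $\det(-\Delta)$ as an explicit functional of the conformal factor, and Onofri \cite{Ono82} proved that the round metric maximizes it. Osgood--Phillips--Sarnak \cite{OPS88} developed the theory in every genus. Morpurgo \cite{Mor96a} proved that the round metric minimizes the finite part of $\zeta_{-\Delta}$ at $p=1$. His proof identifies this statement with the logarithmic Hardy--Littlewood--Sobolev inequality of Carlen--Loss and Beckner \cite{CL92,Bec93}. The last two extremal results rest on exact conformal transformation laws, which are not available at positive mass or at a general value of $p$. The expansion of the determinant for small mass is studied in \cite{FKZ12}.

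Beyond these cases, the known results for the invariants above are local. Morpurgo \cite{Mor96b} showed that the round metric is a local minimizer of the heat trace at each time. Fischetti--Wallis--Wiseman \cite{FWW18} considered free quantum fields on $\R\times\Sigma$ and found that small deformations of a flat spatial geometry lower the free energy. For a scalar field of mass $m$ and curvature coupling $\xi$, the relevant operator is
\begin{equation}\label{eq:field}
 H_g:=-\Delta_g+\xi R_g+m^2,\qquad R_g=2K.
\end{equation}
In \cite{FWW20} they turned to the sphere. For the scalar field and for the Dirac fermion, they showed perturbatively that the round metric is a local maximum of the free energy at fixed area and at any temperature. They also computed the free energy numerically for large axisymmetric deformations. This evidence led them to the conjecture that the maximum is global. To our knowledge, the conjecture was open for every choice of the parameters, including the Casimir energy of the Laplacian.

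The problem cannot be reduced to a comparison of individual eigenvalues. For $k\ge2$, the supremum of $\lambda_k(-\Delta)$ is approached by metrics degenerating to $k$ equal spheres \cite{KNPP21}. Nor does the round metric minimize $\sum_jf(\lambda_j)$ for every convex decreasing $f$. For example, at area $4\pi$ the sum $\sum_j(4-\lambda_j)_+$ equals $10$ on the round sphere, and it tends to $8$ along a degeneration to two equal spheres.

\subsection{Main results}
Our first theorem proves the conjecture of Fischetti--Wallis--Wiseman for the scalar field. The metric is not assumed to be symmetric or close to the round one.

\begin{theorem}[The round sphere maximizes the free energy]\label{thm:free}
Let $g$ be a smooth metric on $\Sph^2$, and let $g_0$ be a round metric of the same area. Let $\xi\in\R$ and $m\ge0$. Assume that the operator $H_g$ in \eqref{eq:field} is positive, or that $\xi=m=0$. Then, for every $T\ge0$,
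\[
 \cF_T(H_g)\le\cF_T(H_{g_0}).
\]
Equality holds if and only if $g$ is round.
\end{theorem}

Positivity of $H_g$ is the stability condition under which the free energy is defined. It is automatic when $\xi=0$ and $m>0$. The proof applies to arbitrary potentials, and it also gives the following statement.

\begin{theorem}[Determinants and zeta functions]\label{thm:zeta}
Let $g$ and $g_0$ be as above, and let $q\in C^\infty(\Sph^2,\R)$. Assume that $H=-\Delta_g+q$ is positive, or that $q=0$. Set $H_0:=-\Delta_{g_0}+\bar q$. Then
\begin{align}
 \det H&\le\det H_0,\label{eq:det}\\
 \zeta_H(p)&\ge\zeta_{H_0}(p)\qquad\text{for }0<p<1,\label{eq:zetaplus}\\
 \zeta_H(p)&\le\zeta_{H_0}(p)\qquad\text{for }-1<p<0.\label{eq:zetaminus}
\end{align}
In each case, equality holds if and only if $g$ is round and $q$ is constant.
\end{theorem}

In particular,
\[
 \det(-\Delta_g+m^2)\le\det(-\Delta_{g_0}+m^2)\qquad\text{for every }m\ge0.
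\]
The case $m=0$ is Onofri's theorem. The endpoint $p=1$ of \eqref{eq:zetaplus} with $q=0$, understood as a statement on finite parts, is the theorem of \cite{Mor96a}. Neither result is used below, and both are recovered.

\subsection{A resolvent trace inequality and the proof strategy}
Both theorems come from a single inequality, which holds in every genus. Let
\[
 \kappa:=\frac{4\pi(1-\gamma)}{A}
\]
be the mean Gauss curvature of $\Sigma$. Let $M_\kappa$ be the complete simply connected surface of constant curvature $\kappa$, and let $k_\kappa(t)$ be the value of its heat kernel on the diagonal. We set
\begin{equation}\label{eq:D}
 D(t):=Z_H(t)-A\,k_\kappa(t)\,e^{-\bar qt}.
\end{equation}
If $\gamma=0$, then $M_\kappa$ is the round sphere of area $A$, and $D=Z_H-Z_{H_0}$. In every genus $D(t)=O(t)$ as $t\downarrow0$; see Lemma~\ref{lem:small}.

\begin{theorem}[A resolvent trace inequality]\label{thm:res}
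Let $(\Sigma,g)$ be a closed connected oriented Riemannian surface, and let $H=-\Delta+q$ be positive. Then
\begin{equation}\label{eq:res}
 \int_0^\infty D(t)\,dt\ge0.
\end{equation}
The inequality is strict if $\gamma\ge1$.
\end{theorem}

On the sphere, \eqref{eq:res} can be written as
\begin{equation}\label{eq:series}
 \sum_{j\ge0}\Bigl(\frac1{\lambda_j(H)}-\frac1{\lambda_j(H_0)}\Bigr)\ge0;
\end{equation}
see Remark~\ref{rem:series}. Replacing $q$ by $q+s$ shows that the Laplace transform of $D$ is nonnegative. Hence $\int_0^\infty wD\,dt\ge0$ for completely monotone weights $w$, and the quantities in Theorems~\ref{thm:free} and~\ref{thm:zeta} are all computed by such weights. In positive genus, the same weights compare $\Sigma$ with the Euclidean or hyperbolic plane; see Corollary~\ref{cor:cm}.

The proof of Theorem~\ref{thm:res} adapts an idea from Caniato's work on the Morse index of minimal surfaces \cite[Section~2]{Can26}, which in turn builds on Hersch, Yang--Yau, and Bourguignon--Li--Yau \cite{Her70,YY80,BLY94}. Caniato maps $\Sigma$ holomorphically to $\CP^{N-1}$ with degree $\gamma+N-1$ and identifies projective space with the rank-one Hermitian projections. He balances the resulting matrix-valued map, and sums a spectral inequality over all of its $N^2$ coordinates. The total energy depends only on the degree, the potential enters through its integral because the map has constant norm, and $N$ is left free. In this way the projective method reaches beyond the first eigenvalue. We apply this scheme to the Green operator and let $N$ tend to infinity.

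Rank-one projections alone do not give a sharp bound, and we use the full osculating flag of the curve. Let $\Pi_k$ be the orthogonal projection onto the $k$-th space of this flag. The maps $\Pi_k$ are classical in the theory of harmonic maps \cite{EW83}. The first two of them were used to estimate $\lambda_1$ by Ros \cite{Ros22,Ros23} and by Karpukhin--Vinokurov \cite{KV22}. Normalize $A=4\pi$, and consider
\[
 \Psi=\sum_{k=1}^Nc_k(\Pi_k-\Pi_{k-1}),\qquad c_k\in\R.
\]
This map has constant norm, and the Pl\"ucker formulas bound its energy by
\[
 4\pi\sum_{k=1}^{N-1}k(N-\kappa k)(c_k-c_{k+1})^2.
\]
The sum is a discretization of the Dirichlet integral of a radial function on $M_\kappa$, written in terms of the enclosed area. Thus every surface carries a family of test maps whose energy is at most that of the corresponding radial functions on the model.

We take the coefficients $c_k$ from the Green function of $M_\kappa$. The variational principle then bounds from below the average of the Green function of $H$ against the squared Bergman kernel of the curve. As $N\to\infty$, this kernel concentrates on the diagonal. Both sides of the bound grow like $\log N$, and the comparison of their constant terms is \eqref{eq:res}.

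\subsection{Related questions}
Three questions are not settled here. The first is whether $Z_{-\Delta_g}(t)\ge Z_{-\Delta_{g_0}}(t)$ on $\Sph^2$ at every single time $t$, as the local result of \cite{Mor96b} and the computations of \cite{FWW20} suggest. We prove this only after integration against completely monotone weights. These weights do not cover $\zeta_H(p)$ for $p>1$.

The second is the conjecture of \cite{FWW20} for the Dirac fermion. The natural analogue of \eqref{eq:res} is then an upper bound for the resolvent, whereas our test maps give lower bounds. Finally, we do not determine the case of equality in \eqref{eq:res} itself. The equality statements in Theorems~\ref{thm:free} and~\ref{thm:zeta} use the whole family of resolvents.

\medskip
Section~\ref{sec:flags} constructs the test maps and proves an estimate for each fixed $N$. Section~\ref{sec:limit} passes to the limit and proves Theorem~\ref{thm:res}. Theorems~\ref{thm:free} and~\ref{thm:zeta} are deduced in Section~\ref{sec:appl}.

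\section{Osculating flags and the finite-dimensional estimate}\label{sec:flags}

Replacing $(g,q)$ by $(c^2g,c^{-2}q)$ replaces $D(t)$ by $D(t/c^2)$. In this section and the next, we may therefore assume that
\[
 A=4\pi,\qquad \kappa=1-\gamma.
\]
We assume that $H$ is positive, we write $\mu:=\bar q>0$, and we let $G(x,y)$ be the integral kernel of $H^{-1}$. The metric and the orientation make $\Sigma$ a Riemann surface, with canonical bundle $\mathcal K_\Sigma$.

The real vector space $\Herm(n)$ of Hermitian $n\times n$ matrices carries the inner product $\langle X,Y\rangle=\tr(XY)$. For $[v]\in\CP^{n-1}$, let $P([v]):=vv^*/|v|^2$. We use the standard identity
\begin{equation}\label{eq:energy}
 \int_\Sigma|d(P\circ\Phi)|^2\,dA=4\pi\deg\Phi^*\mathcal O(1)
\end{equation}
for holomorphic maps $\Phi:\Sigma\to\CP^{n-1}$; see \cite[Lemma~2.3]{Can26}. It holds because $P$ induces twice the Fubini--Study metric in which a line has area $\pi$, and the energy of a holomorphic map is twice its area.

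Fix $N\ge\gamma+2$ and a holomorphic line bundle $L\to\Sigma$ of degree $\gamma+N-1$. Since this degree exceeds $2\gamma$, the Riemann--Roch theorem shows that $L$ has no base points and that $\dim H^0(\Sigma,L)=N$. A basis $s_1,\dots,s_N$ of $H^0(\Sigma,L)$ defines a holomorphic map
\[
 \Phi=[s_1:\cdots:s_N]:\Sigma\to\CP^{N-1}.
\]
The next lemma collects classical facts about its associated curves; see \cite[Chapter~2, Section~4]{GH78} and \cite{EW83}. We include the proof.

\begin{lemma}[Osculating flags]\label{lem:flags}
There are smooth maps $\Pi_k:\Sigma\to\Herm(N)$, $0\le k\le N$, with the following properties.
\begin{enumerate}
\item[(i)] Each $\Pi_k(x)$ is an orthogonal projection of rank $k$, the images of these projections increase with $k$, and $\Pi_1=P\circ\Phi$.
\item[(ii)] If $k\ne l$, then $\langle d\Pi_k(e),d\Pi_l(e)\rangle=0$ for every tangent vector $e$.
\item[(iii)] For $1\le k\le N-1$,
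\[
 \int_\Sigma|d\Pi_k|^2\,dA\le4\pi k(N-\kappa k).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Set $\Pi_0:=0$ and $\Pi_N:=\Id$. In a local coordinate $z$ and a local holomorphic frame of $L$, the sections $s_i$ form a holomorphic function $f$ with values in $\C^N\setminus\{0\}$. Its components are linearly independent, so their Wronskian does not vanish identically. Hence, outside a finite subset of $\Sigma$, the space
\[
 W_k:=\operatorname{span}\{f,f',\dots,f^{(k-1)}\}
\]
has dimension $k$ for every $k\le N$. It does not depend on the coordinate or on the frame.

A change of frame multiplies $f\wedge f'\wedge\cdots\wedge f^{(k-1)}$ by the $k$-th power of the transition function. A change of coordinate multiplies it by the $k(k-1)/2$-th power of the Jacobian. This wedge product is therefore a nonzero holomorphic section of
\[
 \Lambda^k\C^N\otimes L^k\otimes\mathcal K_\Sigma^{k(k-1)/2}.
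\]
Dividing out its zeros gives a holomorphic map $\Phi_k:\Sigma\to\mathbb P(\Lambda^k\C^N)$ with
\begin{equation}\label{eq:plucker}
 \deg\Phi_k^*\mathcal O(1)\le k(\gamma+N-1)+k(k-1)(\gamma-1)=k(N-\kappa k).
\end{equation}
By continuity, $\Phi_k$ takes values in the Grassmannian. It thus extends $W_k$ smoothly to all of $\Sigma$, and the extended spaces are still nested. We let $\Pi_k$ be the orthogonal projection onto $W_k$. This proves (i).

Near a point where the Wronskian does not vanish, choose a smooth unitary frame $u_1,\dots,u_N$ such that $u_1,\dots,u_k$ span $W_k$ for every $k$. Fix a tangent vector $e$ and $1\le k\le N-1$. Differentiating $\Pi_k^2=\Pi_k$ gives
\[
 d\Pi_k(e)=B_k+B_k^*,\qquad B_k:=(\Id-\Pi_k)\,d\Pi_k(e)\,\Pi_k.
\]
For every smooth section $v$ of $W_k$, we have $B_kv=(\Id-\Pi_k)\,dv(e)$. Since $df^{(j)}(e)=f^{(j+1)}dz(e)$, the map $B_k$ vanishes on $W_{k-1}$ and sends $W_k$ into $W_{k+1}$. Consequently,
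\[
 B_k=\beta_k\,u_{k+1}u_k^*
\]
for some $\beta_k\in\C$. The matrices $u_iu_j^*$ are orthonormal, so (ii) holds at this point, and then everywhere by continuity. Moreover, $|d\Pi_k(e)|^2=2|\beta_k|^2$.

The unit vector $u:=u_1\wedge\cdots\wedge u_k$ represents $\Phi_k$. The component of $du(e)$ orthogonal to the line $\C u$ is $\beta_k\,u_1\wedge\cdots\wedge u_{k-1}\wedge u_{k+1}$. Therefore
\[
 |d(P\circ\Phi_k)(e)|^2=2|\beta_k|^2=|d\Pi_k(e)|^2.
\]
Now (iii) follows from \eqref{eq:energy} and \eqref{eq:plucker}.
\end{proof}

We next choose the basis. Equip $L$ with a smooth Hermitian metric $h$, and take $s_1,\dots,s_N$ orthonormal with respect to $\int_\Sigma h(\cdot,\cdot)\,dA$. Define
\[
 b(x):=\sum_{i=1}^N|s_i(x)|_h^2,\qquad
 \cB(x,y):=b(x)\,b(y)\,\langle\Pi_1(x),\Pi_1(y)\rangle.
\]
These are the Bergman function and the squared norm of the Bergman kernel. The matrix $b\,\Pi_1$ has entries $h(s_i,s_j)$. Orthonormality thus says that $\Pi_1$ is balanced with respect to the weight $b$:
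\begin{equation}\label{eq:balanced}
 \int_\Sigma b\,\Pi_1\,dA=\Id.
\end{equation}
It follows that
\begin{equation}\label{eq:B}
 \int_\Sigma b\,dA=N,\qquad \int_\Sigma\cB(x,y)\,dA(y)=b(x),\qquad 0\le\cB(x,y)\le b(x)b(y).
\end{equation}

\begin{proposition}[The Green operator tested on flags]\label{prop:finite}
For $C=(C_1,\dots,C_N)\in\R^N$, set
\[
 J_N(C):=2C_1-\sum_{k=1}^{N-1}k\Bigl(1-\frac{\kappa k}N\Bigr)(C_k-C_{k+1})^2-\frac\mu N\sum_{k=1}^NC_k^2.
\]
Then
\begin{equation}\label{eq:finite}
 \frac{4\pi}N\iint_{\Sigma\times\Sigma}G(x,y)\,\cB(x,y)\,dA(x)\,dA(y)\ge J_N(C).
\end{equation}
\end{proposition}
\begin{proof}
Put $c_k:=C_k/4\pi$ and
\[
 \Psi:=\sum_{k=1}^Nc_k(\Pi_k-\Pi_{k-1})=c_N\Id+\sum_{k=1}^{N-1}(c_k-c_{k+1})\Pi_k.
\]
The differences $\Pi_k-\Pi_{k-1}$ are mutually orthogonal projections of rank one. Hence, at every point,
\[
 |\Psi|^2=\sum_{k=1}^Nc_k^2,\qquad\langle\Pi_1,\Psi\rangle=c_1.
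\]
By parts (ii) and (iii) of Lemma~\ref{lem:flags},
\[
 \int_\Sigma|d\Psi|^2\,dA\le4\pi\sum_{k=1}^{N-1}k(N-\kappa k)(c_k-c_{k+1})^2.
\]

For smooth real functions $v$ and $\psi$, positivity of $H$ applied to $\psi-H^{-1}v$ gives
\[
 \int_\Sigma v\,H^{-1}v\,dA\ge2\int_\Sigma v\psi\,dA-\int_\Sigma\bigl(|\nabla\psi|^2+q\psi^2\bigr)\,dA.
\]
Let $E_1,\dots,E_{N^2}$ be an orthonormal basis of $\Herm(N)$. Apply this inequality with $v=b\,\langle E_\alpha,\Pi_1\rangle$ and $\psi=\langle E_\alpha,\Psi\rangle$, and sum over $\alpha$. By Parseval's identity and \eqref{eq:B},
\begin{align*}
 \iint G\,\cB\,dA\,dA
 &\ge2\int_\Sigma b\,\langle\Pi_1,\Psi\rangle\,dA-\int_\Sigma|d\Psi|^2\,dA-\int_\Sigma q\,|\Psi|^2\,dA\\
 &\ge2Nc_1-4\pi\sum_{k=1}^{N-1}k(N-\kappa k)(c_k-c_{k+1})^2-4\pi\mu\sum_{k=1}^Nc_k^2.
\end{align*}
Multiplying by $4\pi/N$ yields \eqref{eq:finite}.
\end{proof}

\begin{remark}[A check on the constants]
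Take the unit round sphere, $q=\mu$, $N=2$, and the rotation-invariant metric $h$. Then $\cB(x,y)=(1+\cos\dist(x,y))/8\pi^2$, and the left side of \eqref{eq:finite} equals $\mu^{-1}+(\mu+2)^{-1}$. This is also the maximum of $J_2$.
\end{remark}

\section{The limit of large degree}\label{sec:limit}

We now compute both sides of \eqref{eq:finite} as $N\to\infty$. We write $c_E$ for Euler's constant, so that
\begin{equation}\label{eq:euler}
 \sum_{k=1}^{N-1}\frac1k=\log N+c_E+o(1),\qquad -\int_0^\infty e^{-a}\log a\,da=c_E.
\end{equation}
Let $G_*(r)$ be the Green function of $-\Delta+\mu$ on $M_\kappa$, as a function of the distance $r$ from the pole.

The first lemma identifies the integral in \eqref{eq:res} with a difference of regular parts of Green functions. Identities of this kind are well known; see \cite{Mor96a,Ste05} for the Laplacian.

\begin{lemma}[The regular part of the Green function]\label{lem:regular}
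There are a continuous function $\cR$ on $\Sigma\times\Sigma$ and a constant $\cR_*$ such that
\begin{align}
 4\pi G(x,y)&=-\log\frac{\dist(x,y)^2}4+\cR(x,y),\label{eq:reg}\\
 4\pi G_*(r)&=-\log\frac{r^2}4+\cR_*+o(1)\qquad\text{as }r\downarrow0.\label{eq:regmodel}
\end{align}
Moreover,
\begin{equation}\label{eq:traceformula}
 \int_0^\infty D(t)\,dt=\frac1{4\pi}\int_\Sigma\cR(x,x)\,dA(x)-\cR_*.
\end{equation}
\end{lemma}
\begin{proof}
Let $p_t(x,y)$ be the kernel of $e^{-tH}$, so that $G=\int_0^\infty p_t\,dt$ off the diagonal. Put $a:=\dist(x,y)^2/4$. The Minakshisundaram--Pleijel expansion \cite[Chapter~2]{BGV92} gives
\begin{equation}\label{eq:parametrix}
 \sup_{0<t\le1}\ \sup_{x,y\in\Sigma}\Bigl|p_t(x,y)-\frac{e^{-a/t}}{4\pi t}\Bigr|<\infty.
\end{equation}
Indeed, near the diagonal $p_t=(4\pi t)^{-1}e^{-a/t}(1+O(a))+O(1)$, and $(a/t)e^{-a/t}$ is bounded. Away from the diagonal both terms in \eqref{eq:parametrix} are bounded.

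Since $H$ is positive, $p_t$ decays exponentially as $t\to\infty$, uniformly on $\Sigma\times\Sigma$. By dominated convergence,
\[
 \rho(x,y):=\int_0^\infty\Bigl(4\pi p_t(x,y)-\mathbf 1_{\{t\le1\}}\frac{e^{-a/t}}t\Bigr)\,dt
\]
is continuous on $\Sigma\times\Sigma$. The function
\[
 E(a):=\log a+\int_0^1\frac{e^{-a/t}}t\,dt
\]
extends continuously to $a=0$. Thus \eqref{eq:reg} holds with $\cR=\rho+E(a)$.

The heat kernel of $-\Delta+\mu$ on $M_\kappa$ satisfies the same estimates near the diagonal; see \cite{Cha84}. The same argument gives \eqref{eq:regmodel}, with
\[
 \cR_*=\int_0^\infty\Bigl(4\pi k_\kappa(t)e^{-\mu t}-\frac{\mathbf 1_{\{t\le1\}}}t\Bigr)\,dt+E(0).
\]
Therefore
\[
 \cR(x,x)-\cR_*=4\pi\int_0^\infty\bigl(p_t(x,x)-k_\kappa(t)e^{-\mu t}\bigr)\,dt.
\]
Integrating over $\Sigma$, whose area is $4\pi$, proves \eqref{eq:traceformula}.
\end{proof}

We now specify the line bundles. Fix a holomorphic line bundle $L_1$ of degree one. Since $\frac12dA$ has total mass $2\pi$, there is a Hermitian metric $h_1$ on $L_1$ whose curvature form is $\frac12dA$. For each $N$, we take
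\[
 L:=L_1^{\gamma+N-1},\qquad h:=h_1^{\gamma+N-1},
\]
and we write $b_N$ and $\cB_N$ for the corresponding functions $b$ and $\cB$. With this choice, the weight in \eqref{eq:balanced} is asymptotically constant.

The next lemma needs only a weak form of the Bergman kernel asymptotics that go back to Tian \cite{Tia90}. We obtain it by comparing the sub-mean-value inequality with the dimension of $H^0(\Sigma,L)$, in the manner of Berman \cite{Ber04}.

\begin{lemma}[Concentration on the diagonal]\label{lem:conc}
We have
\[
 \limsup_{N\to\infty}\Bigl(\frac{4\pi}N\iint G\,\cB_N\,dA\,dA-\log N\Bigr)
 \le c_E+\frac1{4\pi}\int_\Sigma\cR(x,x)\,dA(x).
\]
\end{lemma}
\begin{proof}
Set $X_N(x,y):=\frac N4\dist(x,y)^2$.

\medskip\noindent
\textbf{Step 1: a local estimate.}
Fix $0\le a<a'<\infty$ and $\varepsilon>0$. We claim that, for all large $N$, all $x\in\Sigma$, and all $\sigma\in H^0(\Sigma,L)$,
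\begin{equation}\label{eq:submean}
 \int_{\{a<X_N(x,\cdot)<a'\}}|\sigma|_h^2\,dA\ge\frac{4\pi}N\bigl(e^{-a}-e^{-a'}-\varepsilon\bigr)|\sigma(x)|_h^2.
\end{equation}
Choose a holomorphic coordinate $z$ centered at $x$ with $g=(1+O(|z|))|dz|^2$. Choose also a holomorphic frame $\mathbf e$ of $L_1$ near $x$ such that
\[
 |\mathbf e|_{h_1}^2=e^{-\varphi},\qquad\varphi=\tfrac14|z|^2+O(|z|^3).
\]
Such a frame exists because the harmonic terms of degree at most two in $\varphi$ can be removed by a change of frame. The coefficient of $|z|^2$ is determined by $i\partial\bar\partial\varphi=\frac12dA$. By compactness, the size of the chart and the error terms can be taken uniform in $x$.

Write $\sigma=u\,\mathbf e^{\gamma+N-1}$ with $u$ holomorphic, and fix a small $\delta>0$. For large $N$, the domain of integration in \eqref{eq:submean} contains the annulus
\[
 a+\delta<\tfrac N4|z|^2<a'-\delta.
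\]
On this annulus,
\[
 |\sigma|_h^2\,dA=\bigl(1+O(N^{-1/2})\bigr)|u|^2e^{-N|z|^2/4}\,d^2z,
\]
where $d^2z$ is Lebesgue measure. The mean of $|u|^2$ over each circle centered at the origin is at least $|u(0)|^2=|\sigma(x)|_h^2$. The integral of $e^{-N|z|^2/4}$ over the annulus is $\frac{4\pi}N(e^{-a-\delta}-e^{-a'+\delta})$. Taking $\delta$ small proves the claim.

\medskip\noindent
\textbf{Step 2: the limiting distribution.}
Given $x$, identify the fiber $L_x$ isometrically with $\C$, and let $\sigma:=\sum_i\overline{s_i(x)}\,s_i$. Then
\[
 |\sigma(y)|_h^2=\cB_N(x,y),\qquad|\sigma(x)|_h^2=b_N(x)^2.
\]
Apply \eqref{eq:submean} to this section with $a=0$, with $a'$ large, and with $\varepsilon$ small. In view of \eqref{eq:B}, we obtain
\begin{equation}\label{eq:supb}
 \sup_\Sigma b_N\le(1+o(1))\frac N{4\pi}.
\end{equation}
Since $\int_\Sigma b_N\,dA=N$, it follows that $b_N/N\to1/4\pi$ in $L^1(\Sigma)$.

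By \eqref{eq:B}, the measure $\mathbb P_N:=N^{-1}\cB_N\,dA\,dA$ is a probability measure on $\Sigma\times\Sigma$, with first marginal $N^{-1}b_N\,dA$. We write $\mathbb E_N$ for its expectation. Integrate \eqref{eq:submean} over $x$, and use the Cauchy--Schwarz inequality $\int_\Sigma b_N^2\,dA\ge N^2/4\pi$. This gives
\[
 \liminf_{N\to\infty}\mathbb P_N(a<X_N<a')\ge e^{-a}-e^{-a'}
\]
for all $0\le a<a'<\infty$. By the portmanteau theorem, $X_N$ converges in law to an exponential random variable of mean one.

\medskip\noindent
\textbf{Step 3: the average of the Green function.}
By \eqref{eq:reg},
\[
 \frac{4\pi}N\iint G\,\cB_N\,dA\,dA-\log N=\mathbb E_N[-\log X_N]+\mathbb E_N[\cR].
\]
Step 2 shows that $\dist(x,y)\to0$ in $\mathbb P_N$-probability, and that the first marginal converges to $dA/4\pi$. Since $\cR$ is uniformly continuous,
\[
 \mathbb E_N[\cR]\to\frac1{4\pi}\int_\Sigma\cR(x,x)\,dA(x).
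\]
Next, \eqref{eq:B} and \eqref{eq:supb} give $\cB_N\le C_0N^2$ for a constant $C_0$. Geodesic discs of radius $r$ have area $O(r^2)$. Hence $\mathbb P_N(X_N<a)\le C_0'a$ for all $a>0$, with $C_0'$ independent of $N$. The negative parts of $\log X_N$ are therefore uniformly integrable, and their expectations converge. Applying Fatou's lemma to the positive parts and using \eqref{eq:euler}, we get
\[
 \limsup_{N\to\infty}\mathbb E_N[-\log X_N]\le c_E.
\]
This completes the proof.
\end{proof}

It remains to evaluate the right side of \eqref{eq:finite} on a suitable vector.

\begin{lemma}[The radial problem]\label{lem:radial}
There are vectors $C^{(N)}\in\R^N$ and a constant $\eta\ge0$ such that
\[
 J_N\bigl(C^{(N)}\bigr)=\log N+c_E+\cR_*+\eta+o(1)\qquad\text{as }N\to\infty.
\]
We have $\eta=0$ if $\gamma=0$, and $\eta>0$ if $\gamma\ge1$.
\end{lemma}
\begin{proof}
For $0<\tau\le1$, let $r(\tau)$ be the radius of a geodesic disc $\Omega_\tau\subset M_\kappa$ of area $4\pi\tau$. If $\gamma=0$, then $\Omega_1$ is the whole sphere. Set
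\[
 F(\tau):=4\pi G_*(r(\tau)).
\]
This function is positive and continuous on $(0,1]$. Since $\tau\sim r(\tau)^2/4$, equation \eqref{eq:regmodel} gives
\begin{equation}\label{eq:F0}
 F(\tau)=-\log\tau+\cR_*+o(1)\qquad\text{as }\tau\downarrow0.
\end{equation}

The boundary of $\Omega_\tau$ has squared length $16\pi^2\tau(1-\kappa\tau)$. The flux of $-\nabla G_*$ through this boundary is therefore
\[
 \Theta(\tau):=-\tau(1-\kappa\tau)F'(\tau).
\]
The equation $(-\Delta+\mu)G_*=\delta$ and the divergence theorem yield
\begin{equation}\label{eq:flux}
 \Theta(\tau)=1-\mu\int_0^\tau F(\tau')\,d\tau'=\mu\int_{M_\kappa\setminus\Omega_\tau}G_*.
\end{equation}
The last equality uses $\mu\int_{M_\kappa}G_*=1$, which holds because the heat kernel of $M_\kappa$ has total mass one. We define
\[
 \eta:=\Theta(1)F(1).
\]
By \eqref{eq:flux}, this number vanishes if $\gamma=0$ and is positive otherwise.

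Equation \eqref{eq:flux} also shows that $F'$ is continuous on $(0,1]$. When $\kappa=1$, continuity at $\tau=1$ follows from $\Theta(\tau)=\mu\int_\tau^1F$. Furthermore, $\Theta(\tau)=1+O(\tau|\log\tau|)$ as $\tau\downarrow0$. Consequently, the functions
\[
 \phi_1(\tau):=-F'(\tau)-\frac1\tau,\qquad\phi_2(\tau):=-\Theta(\tau)F'(\tau)-\frac1\tau
\]
are continuous on $(0,1]$ and are $O(1+|\log\tau|)$. In particular, their Riemann sums at the points $k/N$ converge to their integrals.

Define the components of $C=C^{(N)}$ by
\[
 C_k:=F(1)-\frac1N\sum_{j=k}^{N-1}F'\Bigl(\frac jN\Bigr),\qquad1\le k\le N.
\]
We evaluate the three terms of $J_N(C)$ in turn.

First, $F(\tau)=F(1)-\log\tau+\int_\tau^1\phi_1$, so \eqref{eq:F0} gives $F(1)+\int_0^1\phi_1=\cR_*$. Hence, by \eqref{eq:euler},
\begin{equation}\label{eq:term1}
 C_1=F(1)+\sum_{j=1}^{N-1}\frac1j+\frac1N\sum_{j=1}^{N-1}\phi_1\Bigl(\frac jN\Bigr)=\log N+c_E+\cR_*+o(1).
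\end{equation}
Second, $C_k-C_{k+1}=-F'(k/N)/N$. Therefore
\begin{equation}\label{eq:term2}
\begin{aligned}
 \sum_{k=1}^{N-1}k\Bigl(1-\frac{\kappa k}N\Bigr)(C_k-C_{k+1})^2
 &=-\frac1N\sum_{k=1}^{N-1}(\Theta F')\Bigl(\frac kN\Bigr)\\
 &=\log N+c_E+\int_0^1\phi_2\,d\tau+o(1).
\end{aligned}
\end{equation}
Third, $C_{\lceil N\tau\rceil}\to F(\tau)$ for every $\tau\in(0,1]$, and $C_{\lceil N\tau\rceil}=O(1+|\log\tau|)$ uniformly in $N$. Dominated convergence gives
\begin{equation}\label{eq:term3}
 \frac\mu N\sum_{k=1}^NC_k^2=\mu\int_0^1F^2\,d\tau+o(1).
\end{equation}

Finally, $\Theta'=-\mu F$, so that $\phi_2+\mu F^2=-(\Theta F)'-1/\tau$. Using \eqref{eq:F0} once more,
\begin{equation}\label{eq:parts}
 \int_0^1\bigl(\phi_2+\mu F^2\bigr)\,d\tau=\lim_{\tau\downarrow0}\bigl(\Theta(\tau)F(\tau)+\log\tau\bigr)-\eta=\cR_*-\eta.
\end{equation}
Subtract \eqref{eq:term2} and \eqref{eq:term3} from twice \eqref{eq:term1}. By \eqref{eq:parts}, the result is $\log N+c_E+\cR_*+\eta+o(1)$.
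\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:res}]
Apply Proposition~\ref{prop:finite} with the vector $C^{(N)}$, subtract $\log N$, and let $N\to\infty$. Lemmas~\ref{lem:conc} and~\ref{lem:radial} give
\[
 c_E+\frac1{4\pi}\int_\Sigma\cR(x,x)\,dA(x)\ge c_E+\cR_*+\eta.
\]
By \eqref{eq:traceformula}, this means that $\int_0^\infty D\,dt\ge\eta$. Here $\eta\ge0$, and $\eta>0$ when $\gamma\ge1$.
\end{proof}

\section{Determinants, zeta functions, and the free energy}\label{sec:appl}

In this section the area is arbitrary. We assume that $H$ is positive, or that $\gamma=0$ and $q=0$. In both cases $D(t)$ decays exponentially as $t\to\infty$. In the second case this is because the zero eigenvalues of the two spheres cancel in \eqref{eq:D}.

\begin{lemma}[The heat trace at small times]\label{lem:small}
As $t\downarrow0$, we have $D(t)=\alpha t+O(t^2)$, where
\[
 \alpha=\frac1{4\pi}\int_\Sigma\left[\frac12\Bigl(q-\bar q-\frac{K-\kappa}3\Bigr)^2+\frac{(K-\kappa)^2}{90}\right]dA.
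\]
In particular, $\alpha>0$ unless $K$ and $q$ are both constant.
\end{lemma}
\begin{proof}
We use the standard expansion \cite[Section~4.1]{Gil95}
\[
 Z_H(t)=\frac1{4\pi}\int_\Sigma\left[\frac1t+\Bigl(\frac K3-q\Bigr)+t\Bigl(\frac{K^2}{15}-\frac{Kq}3+\frac{q^2}2\Bigr)\right]dA+O(t^2).
\]
The function $Ak_\kappa(t)e^{-\bar qt}$ has the same expansion, with $K$ and $q$ replaced by their means $\kappa$ and $\bar q$. The first two terms therefore cancel in $D$. The third integrand is the quadratic form $\frac12(q-K/3)^2+K^2/90$ in $(K,q)$. Subtracting its value at the means gives the formula for $\alpha$.
\end{proof}

\begin{corollary}[Completely monotone weights]\label{cor:cm}
Let $\nu$ be a positive measure on $[0,\infty)$, and set $w(t):=\int e^{-st}\,d\nu(s)$. Suppose that $\int_0^\infty w|D|\,dt<\infty$. Then
\[
 \int_0^\infty w(t)D(t)\,dt\ge0.
\]
If $\nu$ has unbounded support, the inequality is strict unless $K$ and $q$ are both constant.
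\end{corollary}
\begin{proof}
Set $\widehat D(s):=\int_0^\infty e^{-st}D(t)\,dt$. Replacing $q$ by $q+s$ multiplies $D(t)$ by $e^{-st}$. Theorem~\ref{thm:res} thus gives $\widehat D(s)\ge0$ for $s>0$, and then for $s=0$ by continuity. By Fubini's theorem,
\[
 \int_0^\infty wD\,dt=\int\widehat D\,d\nu\ge0.
\]
Lemma~\ref{lem:small} implies that $\widehat D(s)=\alpha s^{-2}+O(s^{-3})$ as $s\to\infty$. If $\alpha>0$, then $\widehat D$ is positive on a half-line, and the last assertion follows.
\end{proof}

From now on $\Sigma=\Sph^2$, so that $D=Z_H-Z_{H_0}$. If $g$ is round and $q$ is constant, then $D=0$.

\begin{proof}[Proof of Theorem~\ref{thm:zeta}]
For $\operatorname{Re}p>1$, the Mellin transform gives
\begin{equation}\label{eq:mellin}
 \zeta_H(p)-\zeta_{H_0}(p)=\frac1{\Gamma(p)}\int_0^\infty t^{p-1}D(t)\,dt.
\end{equation}
By Lemma~\ref{lem:small}, the integral converges absolutely and is holomorphic for $\operatorname{Re}p>-1$. Hence \eqref{eq:mellin} holds in this larger half-plane. Since $1/\Gamma(p)=p+O(p^2)$ near zero,
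\begin{equation}\label{eq:logdet}
 \log\det H-\log\det H_0=-\int_0^\infty\frac{D(t)}t\,dt.
\end{equation}
For $-1<p<1$, we have
\[
 t^{p-1}=\frac1{\Gamma(1-p)}\int_0^\infty e^{-st}s^{-p}\,ds.
\]
By Corollary~\ref{cor:cm}, the integrals in \eqref{eq:mellin} and \eqref{eq:logdet} are therefore nonnegative in this range. They are positive unless $g$ is round and $q$ is constant. The function $\Gamma$ is positive on $(0,1)$ and negative on $(-1,0)$. This proves \eqref{eq:det}, \eqref{eq:zetaplus}, and \eqref{eq:zetaminus}, together with their equality cases.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
Take $q=\xi R_g+m^2$. By the Gauss--Bonnet theorem, $\bar q=\xi R_{g_0}+m^2$. Thus $H=H_g$ and $H_0=H_{g_0}$. The case $T=0$ is \eqref{eq:zetaminus} with $p=-1/2$.

For $T>0$, define
\begin{equation}\label{eq:wT}
 w_T(t):=\frac T{2t}\sum_{n\in\mathbb Z}e^{-4\pi^2n^2T^2t}
 =\frac{t^{-3/2}}{4\sqrt\pi}\sum_{k\in\mathbb Z}e^{-k^2/(4T^2t)}.
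\end{equation}
The two expressions agree by Poisson summation. The first shows that $w_T$ is the Laplace transform of the positive measure
\[
 d\nu(s)=\frac T2\,\#\{n\in\mathbb Z:4\pi^2n^2T^2\le s\}\,ds,
\]
whose support is unbounded. Moreover, $w_T$ is $O(t^{-3/2})$ near zero and bounded at infinity, so $w_TD$ is integrable. By Corollary~\ref{cor:cm},
\begin{equation}\label{eq:wTD}
 \int_0^\infty w_TD\,dt\ge0,
\end{equation}
and the inequality is strict unless $g$ is round.

We evaluate this integral with the second expression in \eqref{eq:wT}. Since $\Gamma(-1/2)=-2\sqrt\pi$, equation \eqref{eq:mellin} shows that the term $k=0$ contributes
\[
 -\frac12\Bigl(\zeta_H\bigl(-\tfrac12\bigr)-\zeta_{H_0}\bigl(-\tfrac12\bigr)\Bigr).
\]
For the remaining terms, recall that
\[
 \int_0^\infty t^{-3/2}e^{-a^2/(4t)-\lambda t}\,dt=\frac{2\sqrt\pi}a\,e^{-a\sqrt\lambda}\qquad(a,\lambda>0).
\]
Each positive eigenvalue $\lambda$ of $H$ thus contributes
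\[
 T\sum_{k\ge1}\frac{e^{-k\sqrt\lambda/T}}k=-T\log\bigl(1-e^{-\sqrt\lambda/T}\bigr),
\]
and each positive eigenvalue of $H_0$ contributes the same expression with the opposite sign. For each operator, the terms have a fixed sign and their sum converges by Weyl's law. This justifies the interchange of sums and integrals. Comparing with \eqref{eq:free}, we find
\[
 \cF_T(H_g)-\cF_T(H_{g_0})=-\int_0^\infty w_TD\,dt.
\]
The theorem now follows from \eqref{eq:wTD}.
\end{proof}

\begin{remark}[The series form of the inequality]\label{rem:series}
Let $H$ be a positive operator on $\Sph^2$. Weyl's law with remainder \cite{Hor68} shows that $\lambda_j(H)$ and $\lambda_j(H_0)$ are both $4\pi j/A+O(\sqrt j)$. For $\varepsilon>0$, the derivative of $f_\varepsilon(\lambda):=e^{-\varepsilon\lambda}/\lambda$ is at most $\lambda^{-2}$ in absolute value. The terms of the series
\[
 \int_\varepsilon^\infty D\,dt=\sum_j\bigl(f_\varepsilon(\lambda_j(H))-f_\varepsilon(\lambda_j(H_0))\bigr)
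\]
are therefore $O(j^{-3/2})$, uniformly in $\varepsilon$. Letting $\varepsilon\downarrow0$ shows that the series in \eqref{eq:series} converges absolutely and equals the integral in \eqref{eq:res}.
\end{remark}

\end{document}
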